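# A local index formula for Riemannian foliations, and equivariant heat traces without logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a local formula for the index of every basic transversally elliptic differential operator on every Riemannian foliation of a closed manifold. This answers El Kacimi's index problem with no assumption on the Molino sheaf or the holonomy, and with no eta invariants. We also prove Richardson's conjecture that the Brüning–Heintze expansion of the equivariant heat trace contains no logarithms, for any compact group action. For operators of Laplace type, the same method removes the logarithmic loss from the equivariant Weyl law.

## 1. Introduction

Cheng, Hsiao and Tsai [CHT1, CHT2] proved heat kernel expansions and a local index formula for operators that are elliptic transversally to a locally free action of $S^1$ or $\mathbb C^*$. There the quotient is an orbifold, and the index formula is a form of Kawasaki's [Ka]. In [CHT2] they leave open the case of other groups and the expansion of the trace integral. The main difficulty in both questions appears when the dimension of the orbits, or of the leaf closures of a foliation, jumps. This paper treats that case.

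### 1.1. The index

Let $\mathcal F$ be a Riemannian foliation of a closed connected manifold $M$. Let $E^\pm$ be Hermitian bundles with unitary connections whose curvatures vanish on contraction with $T\mathcal F$. A section is *basic* if it is parallel along the leaves. Let $D$ map basic sections of $E^+$ to basic sections of $E^-$, and suppose that on local leaf spaces it is an elliptic differential operator.

El Kacimi proved that $D$ has finite index and asked for a formula for it [EK, Problème 2.8.9]. Kawasaki's theorem covers foliations with compact leaves. Beyond that, the best previous results are these.

- Brüning, Kamber and Richardson [BKR] gave a formula for basic Dirac operators. It involves eta invariants.
- Gorokhovsky and Lott [GL] gave a local formula for Dirac operators under three assumptions: the Molino Lie algebra is abelian, the Molino sheaf has trivial holonomy, and all isotropy groups are connected. They left open whether their method extends further.
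- Berline and Vergne [BV] computed the distributional character of a transversally elliptic operator. Vergne [V2] expressed its multiplicities through piecewise polynomial functions on the dual of a Cartan subalgebra. As [GL] explain, the character formula is not explicit enough to yield a local formula for the basic index.

**Theorem A**, stated in §2.3, expresses $\operatorname{ind}D$, for all $\mathcal F$ and $D$, as a finite sum of integrals of compactly supported characteristic forms. The integrals are over strata of the space of leaf closures of a flag bundle over $M$. The theorem also applies to proper cocompact actions of arbitrary Lie groups. As in [GL], "local" refers to the form of the answer. We do not assert pointwise convergence of a heat supertrace.

In general the Molino sheaf has no global sections, so it provides no symmetry with which to localize. Our substitute is the orthogonal projection of a generic vertical vector onto the Molino bundle. It produces a new factor in the formula, a relative Euler class. Section 2.4 shows that this factor can account for the whole index.

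### 1.2. The heat trace

Let a compact Lie group $G$ act isometrically on a closed Riemannian $n$-manifold $W$, and unitarily on a Hermitian bundle $E$. Put $m=\dim W/G$. Let $\Delta\ge0$ be an invariant self-adjoint differential operator on $E$ with principal symbol $|\xi|^2$. Let $\Pi$ be the projection onto invariant sections, and let $\lambda_j^2$, with $\lambda_j\ge 0$, be the eigenvalues of $\Delta$ on its range. Put $\mathcal N(\lambda)=\#\{j:\lambda_j\le\lambda\}$.

Donnelly [Do] and Brüning–Heintze [BH1] found the leading term of $\mathcal N$. We use only their bound $\mathcal N(\lambda)=O(\lambda^m)$.

Brüning and Heintze [BH2] proved in 1984 that $\sum e^{-t\lambda_j^2}$ has an expansion in the functions $t^{k/2}(\log t)^l$. They excluded logarithms when all orbits have the same dimension, and when $G$ is connected of rank one. Richardson conjectured that logarithms never occur, for group actions or for Riemannian foliations [Ri, Conjectures 2.5 and 2.6]. The question is also discussed in [CHT1, BR].

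For general actions, the best known remainder in the Weyl law is Ramacher's $O(\lambda^{m-1}(\log\lambda)^\Lambda)$, where $\Lambda$ depends on the action [Ra]. His result also covers pseudodifferential operators, which we do not treat.

**Theorem B.**

1. *As $t\to0$,*
$$\sum_je^{-t\lambda_j^2}\sim\sum_{k\ge0}\alpha_k\,t^{(k-m)/2}.$$
*More generally, for every differential operator $B$ on $E$, the trace $\operatorname{Tr}(Be^{-t\Delta}\Pi)$ has an expansion in integer powers of $t^{1/2}$.*

2. *If $m\ge1$, then*
$$\mathcal N(\lambda)=\frac{\alpha_0}{\Gamma(1+m/2)}\,\lambda^m+O(\lambda^{m-1}).$$

*The eigenvalues of the basic Laplacian of a Riemannian foliation satisfy the same two formulas, with $m$ the least codimension of a leaf closure.*

Tensoring $E$ with a representation gives the same results for every isotypic component. The remainder in part 2 is optimal for the scalar Laplacian and any orthogonal action on a round sphere, since only $O(\lambda)$ distinct values $\lambda_j$ then lie below $\lambda$.

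Richardson also conjectured that $\alpha_k=0$ for odd $k$ if $G$ preserves an orientation. That clause is false. For $SO(3)$ acting on $S^3$ with two fixed points, the trace is $\sum_{k\ge1}e^{-t(k^2-1)}\sim\frac12e^t(\sqrt{\pi/t}-1)$.

## 2. The index formula

### 2.1. Results used

For $X\in\mathfrak g$ put $X_W(w)=\frac d{dt}\big|_{0}e^{tX}w$. Let $T_G^*W$ be the set of covectors annihilating all $X_W$. An equivariant symbol $\tau$ on $T^*W$ is *transversally elliptic* if its restriction to $T_G^*W$ is invertible outside a compact set. Write $\operatorname{Ind}\tau\in\mathbb Z$ for the multiplicity of the trivial representation in its Atiyah index.

For a Hermitian bundle $V$, let
$$\mathrm{Th}_V(\zeta)=\zeta\wedge-\iota_\zeta:\Lambda^{\rm even}V\to\Lambda^{\rm odd}V\qquad(\zeta\in V)$$
be the Thom symbol. On the zero section it restricts to $\Lambda_{-1}V=\sum(-1)^k\Lambda^kV$.

We use five known facts. The first four come from [At, Lectures 3, 4 and 6]; see also [Pa, PV].

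**(I1)** The index is homotopy invariant and satisfies excision.

**(I2)** Let $G\subset G'$ be compact Lie groups. The identification $T^*_{G'}(G'\times_GW)=G'\times_GT_G^*W$ preserves $\operatorname{Ind}$.

**(I3)** Let $G$ be connected, with maximal torus $T$. The external product with the Dolbeault symbol of $G/T$ preserves $\operatorname{Ind}$.

**(I4)** Let $T$ be a torus and $N\to Y$ a Hermitian $T$-bundle. Suppose $b\in\mathfrak t$ acts trivially on $Y$, and acts on $N$ with eigenvalues in $i\mathbb R_{>0}$. Using an invariant connection, write covectors at $n\in N_y$ as $(\eta,\zeta)\in T_y^*Y\oplus N_y$. For a transversally elliptic symbol $\tau$ on $Y$,
$$\operatorname{Ind}\big(\tau(\eta)\cdot\mathrm{Th}_N(\zeta-bn)\big)=\sum_{k\ge0}\operatorname{Ind}(\tau\otimes\operatorname{Sym}^k\overline N).$$
This is Atiyah's computation of the pushed symbol, combined with multiplicativity on the frame bundle of $N$. To check the signs, take $Y$ a point, $N=\mathbb C$ and $b=i$. The model operator is then $2\partial_{\bar n}+n$, whose $L^2$ kernel is spanned by the functions $n^ke^{-|n|^2/2}$.

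**(I5)** (Kawasaki [Ka]; see also [V1].) Suppose a torus $T$ acts on $Y$ with finite stabilizers. Put $X_\gamma=Y^\gamma/T$, and let $N_\gamma$ be the normal bundle of $Y^\gamma$. Then
$$\operatorname{Ind}\tau=\sum_{\gamma\in T}\int_{T^*X_\gamma}\frac{\operatorname{ch}_\gamma(\tau)\,\hat A(X_\gamma)^2}{\operatorname{ch}_\gamma\Lambda_{-1}(N_\gamma\otimes\mathbb C)}.$$
Cotangent bundles are oriented by $\prod d\xi_j\wedge dx_j$. Here and below, the integral over each component of an orbifold is divided by the order of its generic stabilizer. The case of noncompact $Y$ follows from the compact case by excision and doubling.

### 2.2. Reduction to a torus

A *datum* consists of:

- a compact Lie group $G$, with an invariant inner product on $\mathfrak g$;
- a closed $G$-manifold $W$ and a Euclidean $G$-bundle $Q\to W$;
- an equivariant morphism $\sigma(q):E^+\to E^-$ of complex $G$-bundles, depending smoothly on $q\in Q$ and invertible for $q\neq0$;
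- an equivariant bundle map $a:Q\to TW$ such that
$$A:Q\oplus\mathfrak g\to TW,\qquad A(q,X)=a(q)+X_W,$$
is onto.

We call $\mathcal K=\ker A$ the *Molino bundle*. Give $W$ the metric for which $A^*$ is an isometric embedding. Then $|a^*\xi|=|\xi|$ on $T_G^*W$, so $\sigma\circ a^*$ is transversally elliptic. The *index of the datum* is $\operatorname{Ind}(\sigma\circ a^*)$. Since $\mathcal K^\perp=\operatorname{im}A^*$, we have
$$\mathcal K_w\cap\mathfrak g=\mathfrak g_w,\qquad Q_w=\operatorname{pr}_Q\mathcal K_w\oplus a^*(T_G^*W)_w,\tag{1}$$
and the sum is orthogonal.

**Foliations.** We recall the reduction of Molino and El Kacimi [Mo, EK]. Let $q$ be the codimension of $\mathcal F$. Let $P\to M$ be the bundle of orthonormal frames of $TM/T\mathcal F$, $E^+$ and $E^-$, with structure group $G$.

The foliation lifts horizontally to $P$. The standard horizontal fields $V_1,\dots,V_q$ and the vertical fields form a transverse parallelism. By Molino's theorem, the closures of the lifted leaves are the fibres of an equivariant fibration $P\to W$, and these fields descend to $W$.

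Put $Q=W\times\mathbb R^q$ and $a(e_i)=V_i$. Then $\mathcal K$ is the tangent bundle of the lifted leaf closures modulo that of the lifted leaves. Its fibres are the Molino Lie algebras of the lifted foliation.

Basic sections on $M$ are the same as equivariant vector-valued functions on $W$. Writing $D$ in terms of iterated covariant derivatives turns it into a $G$-invariant polynomial in the $V_i$ with coefficients on $W$. Its principal symbol is $\sigma\circ a^*$, where $\sigma$ is the transverse symbol of $D$. Hence $\operatorname{ind}D$ is the index of this datum.

**Proper actions.** Let a Lie group act properly, effectively and cocompactly on a connected manifold. It preserves a metric and acts freely on the orthonormal frame bundle. Let $W$ be the quotient of that bundle. The same construction turns an invariant elliptic differential operator into a datum, whose index is the index on invariant sections.

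**Lemma 1.** *Neither of the following operations changes the index of a datum.*

1. *For $G\subset G'$, replace $W,Q,a,\sigma$ by the induced objects on $G'\times_GW$.*
2. *For connected $G$, write $\mathfrak g=\mathfrak t\oplus\mathfrak r$, and give $\mathfrak r$ the complex structure of $G/T$. Replace $(G,Q,a,\sigma)$ by $(T,\ Q\oplus\mathfrak r,\ a',\ \sigma\cdot\mathrm{Th}_{\mathfrak r})$, where $a'(q,X)=a(q)-X_W$.*

*Proof.* Part 1 is (I2).

For part 2, use (I3) to pass to the symbol $\sigma(a^*\xi)\cdot\mathrm{Th}_{\mathfrak r}(\eta)$ on $W\times G/T=G\times_TW$. A covector $(\xi,\eta)$ over $W\times\{eT\}$ annihilates the $G$-orbit exactly when $\xi\in T_T^*W$ and $\eta(X)=-\xi(X_W)$ for all $X\in\mathfrak r$. In that case $(a^*\xi,\eta)=a'^*\xi$. Now apply (I2). ∎

Every compact Lie group embeds in a unitary group, so it suffices to treat tori. The first operation induces $\mathcal K$, and the second preserves it.

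For a foliation, enlarge the factor $O(q)$ of $G$ to $U(q)$. Then $W/T$ is the space of leaf closures on the bundle of complete flags of $(TM/T\mathcal F)\otimes\mathbb C$, $E^+$ and $E^-$.

### 2.3. Statement

Fix a datum whose group is a torus $T$.

**Strata.** Let $\mathcal C$ be the finite set of all connected components of stabilizers $T_w$. Each $C\in\mathcal C$ is a coset of a subtorus $H$, with Lie algebra $\mathfrak h$. A superscript $C$ denotes fixed points. Let $N_C$ be the normal bundle of $W^C$, and put
$$W_C=\{w\in W^C:\mathfrak t_w=\mathfrak h\},\qquad X_C=W_C/(T/H),\qquad\mathcal K_C=\mathcal K^C\cap\mathfrak h^\perp.$$
Here $\mathcal K_C$ is a vector bundle on $W^C$. The space $X_C$ is an orbifold, usually noncompact, of locally constant dimension $d_C$. By (1), over $W_C$ there is an isomorphism
$$\mathcal K_C\oplus T^*X_C\cong Q^C,\qquad(k,\eta)\mapsto\operatorname{pr}_Qk+a^*\eta.\tag{2}$$
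We use (2), in this order, to identify orientation bundles. Thom classes $U(\cdot)$ and Euler classes have coefficients in orientation bundles, so no orientability is assumed.

**Chern characters.** Let $V$ be a complex $T$-bundle on $W_C$. Choose an invariant connection with $\nabla_{X_W}=\mathcal L_X$ for all $X\in\mathfrak t\cap\mathfrak h^\perp$. Such connections exist because $\mathfrak t\cap\mathfrak h^\perp$ acts locally freely on $W_C$.

For $z\in C\exp(i\mathfrak h)\subset T_{\mathbb C}$, the form $\operatorname{ch}_zV=\operatorname{tr}(z\,e^{iR^V/2\pi})$ descends to a closed form on $X_C$. The same construction applies to $\sigma|_{Q^C}$. Define $c_z(\sigma)$ on $X_C$ by fibre integration, so that in cohomology
$$\operatorname{ch}_z(\sigma|_{Q^C})=c_z(\sigma)\,U(\mathcal K_C)\,U(T^*X_C).\tag{3}$$

**Euler classes.** For $\beta\in\mathfrak t$, let $\beta_{\mathfrak h}$ be its orthogonal projection to $\mathfrak h$. Call $\beta$ *generic* if, as $\mathfrak h$ runs through the isotropy algebras,

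- the vectors $\beta_{\mathfrak h}$ are pairwise distinct, and
- $\beta_{\mathfrak h}$ acts invertibly on the normal bundle of $W^H$.

These conditions exclude finitely many proper subspaces of $\mathfrak t$. Fix a generic $\beta$ and define the invariant section
$$\kappa=\operatorname{pr}_{\mathcal K}(0,\beta)\qquad\text{of }\mathcal K\subset Q\oplus\mathfrak t.$$
Since $\mathfrak t_w\subset\mathcal K_w$, we have
$$\operatorname{pr}_{\mathfrak t_w}\kappa(w)=\beta_{\mathfrak t_w}.\tag{4}$$
Thus $s_C=\kappa-\beta_{\mathfrak h}$ is a section of $\mathcal K_C$ over the compact manifold $W^C$. On $W^C\setminus W_C$, equation (4) gives
$$|s_C|\ge\min_{\mathfrak h'\ne\mathfrak h}|\beta_{\mathfrak h'}-\beta_{\mathfrak h}|>0.$$
Take a Thom form supported in a disc bundle of smaller radius. Then
$$e_\beta(\mathcal K_C)=s_C^*U(\mathcal K_C)$$
is a closed form with compact support on $X_C$.

**Theorem A.** *For every generic $\beta$, the index of the datum equals*
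$$\sum_{C\in\mathcal C}\int_{X_C}(-1)^{d_C(d_C+1)/2}\,\hat A(X_C)^2\left(\int_C\frac{c_z(\sigma)}{\operatorname{ch}_z\Lambda_{-1}(N_C\otimes\mathbb C)}\bigg|_{z=\gamma\exp(-i\beta_{\mathfrak h})}d\gamma\right)e_\beta(\mathcal K_C),$$
*where $d\gamma$ is the $H$-invariant probability measure on $C$. In particular, by §2.2, this formula computes the index of every operator $D$ as in §1.1, on every Riemannian foliation.*

The denominator is invertible. On the $H$-fixed part of $N_C$, the element $z$ acts as $\gamma$, which has no eigenvalue $1$ there. On the complement, its eigenvalues have modulus different from $1$. The proof shows that the inner integral is a finite sum of Chern–Weil forms. The individual terms of the formula may depend on $\beta$.

### 2.4. Examples

**Riemann–Roch.** Suppose $Q$ is complex and $\sigma=\mathrm{Th}_Q\otimes E$. This holds for the Dolbeault operator of a transversely Hermitian holomorphic foliation, and Lemma 1 preserves this form. With the complex orientation, and with $x_j$ the Chern roots of $Q^C$,
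$$c_z(\sigma)=\operatorname{ch}_z\big(E\otimes\Lambda_{-1}(Q/Q^C)\big)\prod_j\frac{1-e^{x_j}}{x_j}.$$
For the $\mathbb C^*$-manifolds $\Sigma$ of [CHT2], take $W=\Sigma/\mathbb R_+$ and $T=S^1$, let $Q$ be the horizontal bundle, and twist $E$ by a character. Then $\mathcal K=0$, every $C$ is a point, and Theorem A reduces to Kawasaki's formula.

**The Euler class is needed.** The formula of [GL] is supported on the closed leaves. No such formula can hold in general, even when the Molino algebra is abelian and the isotropy is trivial.

Let $\mathcal O\subset M_2(\mathbb R)$ be an order in an indefinite quaternion division algebra over $\mathbb Q$. Let $\Gamma$ be a torsion-free subgroup of finite index in its group of norm one units. Then $S=\Gamma\backslash\mathbb H$ is a closed surface of genus $g\ge2$. Foliate
$$M=(\Gamma\ltimes\mathcal O)\backslash(\mathbb H\times M_2(\mathbb R))$$
by varying the second column. The transversal $\mathbb H\times\mathbb R^2$ has complex coordinates $(\tau,x-\tau y)$ and an $SL_2(\mathbb R)\ltimes\mathbb R^2$-invariant Hermitian metric.

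The first columns of $\mathcal O$ form a subgroup of $\mathbb R^2$ of rank four. The identity component of its closure is a nonzero $\Gamma$-invariant subspace, hence all of $\mathbb R^2$. So the leaf closures are the fibres of $M\to S$, and no leaf is closed.

The basic Dolbeault operator gives a datum with trivial group, $W=S$ and $Q=TS\oplus\mathcal K$. The automorphy factor $(c\tau+d)^{-1}$ shows that $\mathcal K^{\otimes2}=TS$. The index is therefore $-\int_Se(\mathcal K)=g-1\ne0$.

## 3. Proof of Theorem A

Deforming a symbol by a vector field goes back to Atiyah, and the resulting localization method is due to Paradan and Vergne [Pa, PV]. It was applied to foliations with a transverse Lie algebra action in [LLSS]. Here we apply it to the section $\kappa$, which exists without any extra symmetry.

Write $\kappa=(v,\phi)$, where $v$ is a section of $Q$ and $\phi:W\to\mathfrak t$.

**Step 1: localization.** By (1), $v\perp a^*\xi$ for $\xi\in T_T^*W$. Hence $\sigma(a^*\xi+uv)$, for $0\le u\le1$, is a homotopy of transversally elliptic symbols. At $u=1$, it fails to be invertible on $T_T^*W$ only where $\xi=0$ and $v=0$.

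If $v(w)=0$, then $\kappa(w)\in\mathcal K_w\cap\mathfrak t=\mathfrak t_w$, so $\kappa(w)=\beta_{\mathfrak t_w}$ by (4). By genericity, the zero set of $v$ is therefore the disjoint union of the compact sets
$$Z_{\mathfrak h}=\{\kappa=\beta_{\mathfrak h}\}\subset Y_{\mathfrak h}:=\{w:\mathfrak t_w=\mathfrak h\}.$$
By (I1), the index is $\sum_{\mathfrak h}I_{\mathfrak h}$, where $I_{\mathfrak h}$ is the index of $\sigma(a^*\xi+v)$ near $Z_{\mathfrak h}$.

**Step 2: linearization.** Fix $\mathfrak h$. Put $b=\beta_{\mathfrak h}$, $F=W^H$ and $Y=Y_{\mathfrak h}$, so that $Y$ is open in $F$. Let $N$ be the normal bundle of $F$.

Covectors conormal to $F$ lie in $T_T^*W$. Hence $a^*$ embeds $N$ isometrically in $Q|_F$, orthogonally to $Q^H$. The orthogonal projection $\operatorname{pr}_N:Q|_F\to N$ is the normal component of $a$.

Identify a tubular neighbourhood of $F$ equivariantly with a neighbourhood of the zero section of $N$. Identify $Q$ and $E^\pm$ there with pullbacks from $F$. Write points as $(y,n)$ and covectors as $\xi=(\eta,\zeta)$, as in (I4). The vector field $b_W$ is the vertical field $bn$, so
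$$\langle\zeta,bn\rangle=0\qquad\text{on }T_T^*N.\tag{5}$$
Put
$$\Phi_1=a^*\xi+v(y,n),\qquad\Phi_0=\big(a_y^*\eta+v(y,0)\big)+(\zeta-bn)\in Q^H\oplus N,$$
and $\Phi_u=(1-u)\Phi_0+u\Phi_1$.

*Claim.* Over a small invariant neighbourhood $\Omega$ of $Z_{\mathfrak h}$, the zero set of $\Phi_u$ in $T_T^*\Omega$ is $Z_{\mathfrak h}$ for every $u\in[0,1]$.

The condition $\kappa\in\mathcal K$ says that $a(v(w))=-\phi(w)_W(w)$. The function $\phi$ is $H$-invariant and $N^H=0$, so its normal derivative vanishes along $F$. On $Z_{\mathfrak h}$ we have $v=0$ and $\phi=b$. Differentiating in the normal direction therefore gives $\operatorname{pr}_N\partial_nv=-b$ on $Z_{\mathfrak h}$. Also $\operatorname{pr}_Nv(y,0)=0$ for all $y\in F$.

Given $0<\varepsilon<\frac12$, we can thus shrink $\Omega$ so that
$$|\Phi_u-a^*\xi|\le\varepsilon(1+|\xi|),\qquad|\operatorname{pr}_N\Phi_u-(\zeta-bn)|\le(\varepsilon+c|\xi|)\,|n|,$$
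with $c$ independent of $\varepsilon$. At a zero of $\Phi_u$ in $T_T^*\Omega$, the first inequality gives $|\xi|\le2\varepsilon$. The second, together with (5), gives
$$|bn|\le|\zeta-bn|\le(1+2c)\,\varepsilon\,|n|.$$
Since $b$ is invertible on $N$, a small $\varepsilon$ forces $n=0$. There $\Phi_u=\Phi_1$, and Step 1 proves the claim.

The homotopy $\sigma_{(y,un)}(\Phi_u)$ now shows that $I_{\mathfrak h}=\operatorname{Ind}\sigma_y(\Phi_0)$. By (5) and Step 1, $\Phi_0$ has no other zeros on $T_T^*(N|_Y)$. So we may compute this index on all of $N|_Y$.

**Step 3: the normal directions.** Give $N$ the complex structure for which $b$ has eigenvalues in $i\mathbb R_{>0}$. The equivariant Thom isomorphism over the compact manifold $F$ gives $\sigma_0\in K_T(Q^H)$ with
$$\sigma|_{Q^H\oplus N}=\sigma_0\cdot\mathrm{Th}_N,\qquad\text{hence}\qquad\sigma|_{Q^H}=\sigma_0\cdot\Lambda_{-1}N.\tag{6}$$
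Represent $\sigma_0$ by a morphism that is invertible off the zero section, and put $\tau(\eta)=\sigma_0(a^*\eta+v)$ on $Y$. Pull (6) back by $\Phi_0$ and apply (I4). This gives
$$I_{\mathfrak h}=\sum_k\operatorname{Ind}(\tau\otimes\operatorname{Sym}^k\overline N)=\sum_k\operatorname{Ind}\big((\tau\otimes\operatorname{Sym}^k\overline N)^H\big).$$
The second equality holds because $H$ acts trivially on $Y$, so invariant sections take values in the $H$-fixed subbundles. Only finitely many $k$ contribute, since the weights of $b$ on $\operatorname{Sym}^k\overline N$ tend to $-\infty$.

**Step 4: characteristic classes.** The torus $T/H$ acts on $Y$ with finite stabilizers. Its elements with fixed points are the cosets $C\in\mathcal C$ of $H$, and their fixed sets are the $W_C$. Apply (I5), and write $N_C=N'\oplus N$, where $N'$ is the normal bundle of $W_C$ in $Y$.

For $z=\gamma\exp(-ib)$, orthogonality of characters gives
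$$\operatorname{ch}_C(V^H)=\int_C\operatorname{ch}_zV\,d\gamma,$$
where $C$ on the left is viewed as an element of $T/H$. The eigenvalues of $z$ on $\overline N$ have modulus less than $1$. Hence, uniformly in $\gamma$,
$$\sum_k\operatorname{ch}_z\operatorname{Sym}^k\overline N=(\operatorname{ch}_z\Lambda_{-1}\overline N)^{-1}.$$
By (6), $\operatorname{ch}_z\tau=\operatorname{ch}_z\sigma(a^*\eta+v)\big/\operatorname{ch}_z\Lambda_{-1}N$. Since $N_C\otimes\mathbb C=(N'\otimes\mathbb C)\oplus N\oplus\overline N$, we obtain
$$I_{\mathfrak h}=\sum_C\int_{T^*X_C}\hat A(X_C)^2\int_C\frac{\operatorname{ch}_z\sigma(a^*\eta+v)}{\operatorname{ch}_z\Lambda_{-1}(N_C\otimes\mathbb C)}\,d\gamma.$$

Under (2), the vector $a^*\eta+v$ corresponds to $(s_C,\eta)$. By (3), the numerator is therefore $c_z(\sigma)\,e_\beta(\mathcal K_C)\,U(T^*X_C)$ in compactly supported cohomology. Integrate over the cotangent fibres, using
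$$\prod_{j=1}^d d\xi_j\wedge dx_j=(-1)^{d(d+1)/2}\,dx_1\cdots dx_d\,d\xi_1\cdots d\xi_d.$$
Summing over $\mathfrak h$ proves Theorem A. ∎

## 4. Proof of Theorem B

This section uses none of the index theory above. Say that a function of $s$ has a *power expansion* if it is asymptotic to a series $\sum_{k\ge0}c_ks^{-k}$ as $s\to+\infty$. We avoid resolution of singularities. Instead we conjugate into a maximal torus and reduce to bilinear phases on orthants.

### 4.1. Two oscillatory integrals

The first lemma is a smooth analogue of the piecewise polynomiality of multivariate splines.

**Lemma 2.** *Let $\ell_1,\dots,\ell_d$ be real linear forms on $\mathbb R^r$. Let $f$ be smooth on $\mathbb R^r\times[0,\infty)^d$, with all derivatives rapidly decreasing. Then*
$$J(s)=\int_{\mathbb R^r}\int_{[0,\infty)^d}e^{is\sum\ell_j(X)\rho_j}f(X,\rho)\,d\rho\,dX$$
*has a power expansion.*

*Proof.* We use induction on $d$. The case $d=0$ is trivial.

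Suppose first that the $\ell_j$ are independent. Take them as coordinates and integrate out the other coordinates of $X$. With $\hat f$ the partial Fourier transform,
$$J(s)=\int_{[0,\infty)^d}\hat f(s\rho,\rho)\,d\rho=s^{-d}\int_{[0,\infty)^d}\hat f(\eta,\eta/s)\,d\eta.$$
Taylor's formula in the second argument gives the expansion.

Otherwise $\sum c_j\ell_j=0$ for a vector $c$ with some $c_i>0$. Extend $f$ to a Schwartz function by Seeley's extension theorem, and put
$$F(X,\rho)=\int_0^\infty f(X,\rho+uc)\,du.$$
For $\rho$ in the orthant and $u\ge0$, we have $uc_i\le|\rho+uc|$. Hence $u+|\rho|\le\mathrm{const}\cdot|\rho+uc|$, and all derivatives of $F$ decrease rapidly on the orthant.

The operator $c\cdot\partial_\rho$ kills the phase and sends $F$ to $-f$. The divergence theorem gives
$$J(s)=\sum_kc_k\int_{\mathbb R^r}\int_{\rho\ge0,\ \rho_k=0}e^{is\sum\ell_j(X)\rho_j}F(X,\rho).$$
The induction hypothesis applies to each term. ∎

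Now take Euclidean variables $\theta=(X,\theta')$ and $p=(y,z)\in\mathbb R^l\times\mathbb C^k$, where $l+2k\le n$. Given real linear forms $\ell_j$, put
$$w=\big(y,\ \ell_1(X)z_1,\dots,\ell_k(X)z_k,\ 0\big)\in\mathbb R^n.\tag{7}$$
Note that $w$ is linear in $p$.

**Lemma 3.** *For every Schwartz function $f$, the integral $\int e^{is\langle w,\zeta\rangle}f(\theta,p,\zeta)\,d\theta\,dp\,d\zeta$, with $\zeta\in\mathbb R^n$, has a power expansion.*

*Proof.* Write $\zeta=(\eta,\zeta_1,\dots,\zeta_k,\zeta')$ as in (7), and put $z_j^\pm=(z_j\pm\zeta_j)/2$. The phase becomes
$$\langle y,\eta\rangle+\sum_j\ell_j(X)\big(|z_j^+|^2-|z_j^-|^2\big).$$
Integrate out $\theta'$, $\zeta'$ and the arguments of the $z_j^\pm$.

The resulting amplitude is a Schwartz function that is even in each radius $r=|z_j^\pm|$. The operators $r^{-1}\partial_r$ preserve this class. So, as a function of the variables $\rho=r^2\ge0$, the amplitude is smooth with rapidly decreasing derivatives. Moreover $r\,dr=d\rho/2$.

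Split the $\eta$-space into orthants and apply Lemma 2, with $(X,y)$ as the variable in $\mathbb R^r$. ∎

### 4.2. A normal form for the displacement

Put $\delta(g,x)=d(x,gx)$.

**Lemma 4.** *There is $\varepsilon>0$ with the following property. Let $u\in C^\infty(G\times W)$ be supported in $\{\delta<\varepsilon\}$. Then the functional $h\mapsto\int_{G\times W}u\,h(\delta)$ on continuous functions $h$ is a finite sum of functionals*
$$h\mapsto\int u'(\theta,p)\,h\big(|L(\theta,p)w|\big)\,d\theta\,dp.$$
*Here $w$ is as in (7) and $u'\in C_c^\infty$. Near $\operatorname{supp}u'$, the matrix $L$ is smooth and invertible, and $\|(p\cdot\partial_pL)L^{-1}\|<1$.*

*Proof.* Fix $g_0\in G$. Let $\mathfrak z$ be the Lie algebra of its centralizer, and let $\mathfrak t\subset\mathfrak z$ be a Cartan subalgebra. The map
$$\mathfrak z^\perp\times\mathfrak z\to G,\qquad(Y,V)\mapsto e^Yg_0e^Ve^{-Y},$$
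is a local diffeomorphism at $0$.

For $u$ supported near $\{g_0\}\times W$, use these coordinates and then Weyl's integration formula on $\mathfrak z$. The Weyl Jacobian $\prod_{\alpha>0}\alpha(V)^2$ is a polynomial. Since $\delta(kgk^{-1},kx)=\delta(g,x)$, we can substitute $x\mapsto kx$ and integrate out the conjugating variables. This leaves
$$\int_{\mathfrak t}\int_W\tilde u(V,x)\,h\big(\delta(g_0e^V,x)\big)\,dx\,dV,$$
where $\tilde u$ is smooth and is supported where $V$ is small and $\delta(g_0e^V,x)<\varepsilon$.

Let $x_0$ be a fixed point of $g_0$. Write $\mathfrak t=\mathfrak h\oplus\mathfrak h'$ with $\mathfrak h=\mathfrak t_{x_0}$, and correspondingly $V=X+X'$. Let $S$ be the orthogonal complement of $\mathfrak t\cdot x_0$ in $T_{x_0}W$. Use the coordinates $(Y,\nu)\mapsto e^Y\exp_{x_0}\nu$, with $Y\in\mathfrak h'$ and $\nu\in S$. In them, $g_0e^V$ acts by
$$(Y,\nu)\mapsto(Y+X',\ g_0e^X\nu).$$

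Decompose $\nu=(\nu',z,\nu_0)\in S'\oplus\mathbb C^k\oplus S_0$, where:

- $S'=(S^{g_0})^\perp$;
- $S_0$ is fixed by $g_0$ and by $\mathfrak h$;
- $g_0$ fixes $z$, and $X$ acts on $z_j$ by $i\ell_j(X)$.

The coordinate displacement is
$$\big(X',\ (g_0e^X-1)\nu',\ ((e^{i\ell_j(X)}-1)z_j)_j,\ 0\big).$$
For small $X$, this is a smooth invertible matrix applied to (7), with $y=(X',\nu')$ and $\theta'=(Y,\nu_0)$.

Near the diagonal, $\exp_x^{-1}x'$, written in an orthonormal frame, is a smooth invertible matrix applied to $x'-x$. Hence $\delta=|Lw|$ near $(0,x_0)$. The bound on $p\cdot\partial_pL$ holds on a small neighbourhood, because $p=0$ at its centre.

Finitely many such charts cover $\{0\}\times W^{g_0}$. Outside them, $\delta(g_0e^V,x)$ is bounded below by some $\varepsilon(g_0)>0$ for small $V$. Cover $G$ by finitely many of the resulting neighbourhoods of points $g_0$, take the least $\varepsilon(g_0)$, and use partitions of unity. ∎

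Put $j(r)=\int_{S^{n-1}}e^{ir\omega_1}\,d\omega$.

**Proposition 5.** *For $u$ as in Lemma 4, both $\int u\,e^{-s^2\delta^2/4}$ and $\int u\,j(s\delta)$ have power expansions.*

*Proof.* It suffices to treat one term of Lemma 4. For the first integral, use
$$e^{-s^2|Lw|^2/4}=\pi^{-n/2}|\det L|^{-1}\int e^{is\langle w,\zeta\rangle}e^{-|L^{-\top}\zeta|^2}\,d\zeta$$
and apply Lemma 3.

For the second, use $j(s|Lw|)=\int_{S^{n-1}}e^{is\langle w,L^\top\omega\rangle}d\omega$. The term is then the integral of $e^{is\langle w,\zeta\rangle}$ against a smooth compactly supported density on the hypersurface $\{|L^{-\top}\zeta|=1\}$ in $(\theta,p,\zeta)$-space.

The flow $(\theta,p,\zeta)\mapsto(\theta,e^{-\mu}p,e^\mu\zeta)$ preserves the phase. Along it, $\omega=L^{-\top}\zeta$ satisfies
$$\dot\omega=\omega+\big((p\cdot\partial_pL)L^{-1}\big)^\top\omega.$$
So $\langle\dot\omega,\omega\rangle>0$, and the flow is transverse to the hypersurface.

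Average the density along the flow against a narrow bump function of $\mu$ with integral one. This does not change the integral. It replaces the density by a smooth compactly supported density on the whole space, so Lemma 3 applies. ∎

### 4.3. The heat trace

Take $\varepsilon$ smaller than the injectivity radius. If $k_t$ is the heat kernel, then
$$\operatorname{Tr}(Be^{-t\Delta}\Pi)=\int_G\int_W\operatorname{tr}\big((B_xk_t)(x,gx)\,g\big)\,dx\,dg.$$
The Minakshisundaram–Pleijel expansion of $k_t$ holds with all derivatives [BGV, Chapter 2]. Hence, up to an error of any prescribed order in $t$, the trace is a finite sum of terms
$$t^{k-n/2}\int u_k\,e^{-\delta^2/4t},\qquad k\in\mathbb Z,$$
with $u_k$ as in Lemma 4.

Proposition 5 with $s=t^{-1/2}$ gives an expansion in integer powers of $t^{1/2}$. For $B=1$, the bound $\mathcal N(\lambda)=O(\lambda^m)$ shows that it begins at $t^{-m/2}$. This proves part 1.

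### 4.4. The Weyl law

We use the Hadamard parametrix ([Hö, §§17.4–17.5]; for bundles see [BGP, Chapter 2]). For $|t|<\varepsilon/2$ and any $K$, the kernel of $\cos(t\sqrt\Delta)$ is, modulo a $C^K$ function of $(t,x,y)$, a finite sum of distributions
$$u_k(x,y)\int_0^\infty j\big(s\,d(x,y)\big)\,\big[(s^{-1}\partial_s)^k\cos ts\big]\,s^{n-1}\,ds.$$
Here $k\ge0$, and $u_k$ is smooth and supported in $\{d(x,y)<\varepsilon\}$.

Choose an even Schwartz function $\psi>0$ with $\int\psi=1$ and $\operatorname{supp}\hat\psi\subset(-\varepsilon/2,\varepsilon/2)$. Put
$$f_\lambda(s)=\psi(\lambda-s)+\psi(\lambda+s)=\frac1\pi\int\hat\psi(t)\,e^{it\lambda}\cos ts\,dt.$$
Up to $O(\lambda^{-K})$, the trace $\sum_jf_\lambda(\lambda_j)$ is then a finite sum of integrals
$$\int_0^\infty J_k(s)\,\big[(s^{-1}\partial_s)^kf_\lambda(s)\big]\,s^{n-1}\,ds.$$
Each $J_k$ is bounded and has a power expansion, by Proposition 5.

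Since $f_\lambda$ is even, the bracket is $O(\lambda^{-\infty})$ uniformly for $s\le\lambda/2$. For $s\ge\lambda/2$, insert the expansion of $J_k$ and expand the powers of $s$ about $s=\lambda$. Also $\sum_j\psi(\lambda+\lambda_j)=O(\lambda^{-\infty})$. We obtain
$$(\psi*\mathcal N)'(\lambda)=\sum_j\psi(\lambda-\lambda_j)\sim\sum_{i\in\mathbb Z,\ i<n}b_i\lambda^i.\tag{8}$$
Since $\psi*\mathcal N=O(\lambda^m)$, we have $b_i=0$ for $i\ge m$.

We finish with Hörmander's Tauberian argument. Because $\psi>0$, (8) gives $\mathcal N(\lambda+1)-\mathcal N(\lambda)=O((1+|\lambda|)^{m-1})$. Hence
$$|\mathcal N(\lambda-\mu)-\mathcal N(\lambda)|\le\mathrm{const}\cdot(1+|\mu|)^m(1+|\lambda|)^{m-1},$$
and so $\mathcal N-\psi*\mathcal N=O(\lambda^{m-1})$. Integrating (8) yields
$$\mathcal N(\lambda)=\frac{b_{m-1}}m\lambda^m+b_{-1}\log\lambda+O(\lambda^{m-1}).$$

For $m\ge2$, the logarithm is absorbed in the remainder. For $m=1$, the formula implies that the heat trace equals $\mathrm{const}\cdot t^{-1/2}-\frac12b_{-1}\log t+O(1)$, so $b_{-1}=0$ by part 1. Comparing leading terms with part 1 identifies the constant. This proves part 2.

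### 4.5. Foliations

The basic Laplacian is the operator of the quadratic form $\int_M|df|^2$ on basic functions. Under the reduction of §2.2, this form becomes $\int_W|a^*df|^2$ on $G$-invariant functions, integrated against the smooth invariant density pushed forward from $P$. For invariant $f$ we have $|a^*df|=|df|$. So the basic Laplacian is the invariant part of a weighted Laplacian on $W$, and parts 1 and 2 apply. This completes the proof of Theorem B. ∎
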